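\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{no}[thm]{Notation}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\ax}{\mathrm{Ax}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cen}{\mathrm{cen}}

\begin{document}
\title[The critical density of group actions]{The critical density of group actions with a contracting element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a proper action of a group $G$ with a contracting element, we study the quotient by exponentially many elements drawn uniformly from a large ball. Below a critical density, the quotient is acylindrically hyperbolic and its growth rate tends to that of $G$. The critical density is $\min\{1/2,1-\delta_*/\delta_G\}$, where $\delta_*$ measures the non-hyperbolic part of the action and the centralizers of torsion. It is often smaller than Gromov's value $1/2$. For the mapping class group of genus $g\ge3$ acting on Teichm\"uller space it equals $1/(6g-6)$, and above it the quotient is trivial.

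The proof uses a decomposition of geodesic polygons into bands, an encoding of relators that comes from acylindricity, and the planar separator theorem. Further applications concern Kleinian groups, relatively hyperbolic groups and hyperbolic groups with torsion.
\end{abstract}
\maketitle

\section{Introduction}
Let a group $G$ act properly by isometries on a proper geodesic space $(X,d_X)$ with a basepoint $o$. Put $|g|=d_X(o,go)$ and $B(n)=\{g\in G:|g|\le n\}$. The \textit{growth rate} of a subset $A\subset G$ is
$$\delta_A=\limsup_{n\to\infty}\frac{\log\sharp(A\cap B(n))}{n}.$$
The growth rate $\delta_{\bar G}$ of a quotient $\bar G$ is obtained by counting the images of the balls $B(n)$. Throughout the paper, $G$ has no nontrivial finite normal subgroup, and $\delta=\delta_G$ is finite and is a true limit. The limit exists for word metrics, and for all actions with a contracting element \cite{Yang}.

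He, Liu and Yang \cite{HLY} showed that, in the presence of a contracting element, a non-elementary group has quotients by infinite normal subgroups whose growth rates tend to $\delta$. Ding and Yang \cite{DY1} proved the same for word metrics on acylindrically hyperbolic groups. The quotients in \cite{HLY} are defined by one carefully chosen relation. We ask whether such large quotients are typical, and how many relations a group can bear before they disappear.

Gromov's density model \cite{Gro} makes this precise. Given $0<d<1$, draw $\lfloor e^{d\delta\ell}\rfloor$ \textit{relators} $r_1,r_2,\dots$ independently and uniformly from $B(\ell)$. Let $N$ be their normal closure, and call $\bar G=G/N$ the \textit{random quotient at density $d$}. A property holds \textit{a.a.s.} if its probability tends to $1$ as $\ell\to\infty$. The closest earlier results, in variants of this model, are the following.
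\begin{enumerate}
\item For word metrics on hyperbolic groups with ``harmless'' torsion, the quotient is hyperbolic below density $1/2$ and collapses above it \cite{Gro,Oll1}. In the torsion-free case its growth rate tends to $\delta$ \cite{Oll2}. Some condition on torsion is needed \cite[Appendix C]{Oll1}; see also \cite[Question 1]{Ash}.
\item Tsai \cite{Tsai} found the density up to which a free factor embeds in a random quotient of a free group.
\item For free products, with syllables drawn from finite sets, the threshold is $1/2$ \cite{EKMNS}.
\item Quotients of acylindrically hyperbolic groups by a fixed number of long random walks are studied in \cite{MT,ABMNR,CT}.
\end{enumerate}

For a general action a new difficulty arises. The ball contains elements that spend their time in a cusp or in a product region. They may be exponentially rare, but an exponentially large sample can meet them. To measure this effect we compare $X$ with a hyperbolic space.

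\begin{dfn}
Let $Y$ be a hyperbolic Cayley graph of $G$, for a possibly infinite generating set $\Sigma$, on which $G$ acts acylindrically and non-elementarily. We call $Y$ a \textit{shadow} of the action if there are a map $\pi:X\to G$ and a constant $D\ge1$ such that:
\begin{enumerate}
\item[\textbf{(S1)}] $d_Y(\pi(gx),g\pi(x))\le D$ and $d_Y(\pi x,\pi x')\le Dd_X(x,x')+D$ for all $g,x,x'$;
\item[\textbf{(S2)}] for every $T$ there is $M$ such that $d_X(x,x')\le T$ and $d_Y(\pi x,\pi x')>D$ imply $d_X(x,Go)\le M$.
\end{enumerate}
\end{dfn}
A hyperbolic graph with a cobounded action is equivariantly quasi-isometric to a Cayley graph, so such graphs may be used as well. Every proper action of a non-elementary group with a contracting element has a shadow (Lemma \ref{exist}). So does the action of a finitely generated acylindrically hyperbolic group on any of its locally finite Cayley graphs.

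Write $\|g\|=d_Y(1,g)$ and let $C(u)$ be the centralizer of $u$. Define
$$\delta_Y=\lim_{\eta\to0}\limsup_{n\to\infty}\frac{\log\sharp\{g\in B(n):\|g\|\le\eta n\}}{n},\qquad \delta_\cen=\sup_{u\ne1}\delta_{C(u)}.$$
Put $\delta_*=\max\{\delta_Y,\delta_\cen\}$. If $G$ is torsion-free, then $\delta_*=\delta_Y$ (Lemma \ref{centr}). The \textit{critical density} is
$$d_c=\min\Big\{\frac12,\ 1-\frac{\delta_*}{\delta}\Big\}.$$

\begin{thm}\label{main}
Let $Y$ be a shadow and let $0<d<d_c$. There is $c>0$ such that, for every $\ve>0$, the following hold a.a.s.
\begin{enumerate}
\item Each $g\in N$ is a product of at most $\|g\|/(c\ell)$ conjugates of relators and their inverses. In particular, $\|g\|\ge c\ell$ for $1\ne g\in N$, and all subgroups with bounded orbits in $Y$ embed in $\bar G$.
\item The graph $Y/N$ is hyperbolic, and $\bar G$ is acylindrically hyperbolic.
\item The subgroup $N$ is infinite, and $\delta_{\bar G}>\delta-\ve$.
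\end{enumerate}
\end{thm}

The value of $d_c$ cannot be improved for any action or any shadow.

\begin{thm}\label{sharp}
Let $d>d_c$. For every $\eta>0$ there is a sequence of radii $\ell\to\infty$ along which $N$ a.a.s.\ contains an element $g\neq1$ with $\|g\|\le\eta\ell$. If $d>1/2$ and $G$ is finitely generated, then $\bar G$ is a.a.s.\ trivial.
\end{thm}

\begin{rmk}
Between $d_c$ and $1/2$ the quotient need not collapse. An example is a free group whose shadow is obtained by coning off a large free factor \cite{Tsai}. We do not describe this range in general, and we do not treat $d=d_c$. In the next two applications, however, the collapse takes place exactly at $d_c$.
\end{rmk}

Our principal application is to mapping class groups. Here $\delta=6g-6$ by \cite{ABEM}.

\begin{thm}\label{mcg}
Let $G=\Mod(S_g)$, $g\ge3$, act on Teichm\"uller space with the Teichm\"uller metric.
\begin{enumerate}
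\item If $d<\frac1{6g-6}$, then a.a.s.\ $\bar G$ is acylindrically hyperbolic and every curve stabilizer embeds in it. Moreover, $\delta_{\bar G}\to6g-6$ in probability.
\item If $d>\frac1{6g-6}$, then $\bar G$ is a.a.s.\ trivial.
\end{enumerate}
\end{thm}

Thus the number of random mapping classes from $B(\ell)$ needed to normally generate $\Mod(S_g)$ is $e^{(1+o(1))\ell}$, whatever the genus.

\begin{cor}\label{klein}
Let $G$ be a torsion-free, non-elementary, geometrically finite group of isometries of $\mathbb H^n$. Let $k$ be the largest rank of a cusp, with $k=0$ if there is none. Below the density $\min\{1/2,1-k/(2\delta)\}$, the conclusions of Theorem \ref{main} hold for the Cayley graph relative to the cusp subgroups. Above it, $\bar G$ is a.a.s.\ abelian.
\end{cor}

For lattices this density is $1/2$. For a Fuchsian group of the second kind with a cusp it is $1-1/(2\delta)<1/2$, although the group is free.

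\begin{cor}\label{relhyp}
Let $G$ be a non-elementary group with a word metric from a finite generating set, hyperbolic relative to proper subgroups $P_1,\dots,P_k$. For the relative Cayley graph $Y$ we have $\delta_Y=\max_i\delta_{P_i}$. Below $d_c$, the quotient is a.a.s.\ hyperbolic relative to the embedded images of the $P_i$.

In particular, if $G$ is hyperbolic, with arbitrary torsion, then $d_c=\min\{1/2,\,1-\delta_\cen/\delta\}$, and $\bar G$ is a.a.s.\ hyperbolic below this density.
\end{cor}

\begin{cor}\label{positive}
Let $G$ be torsion-free and non-elementary. Suppose that the action has a contracting element and is statistically convex-cocompact in the sense of \cite{Yang}, or that $G$ is acylindrically hyperbolic and $X$ is a locally finite Cayley graph. Then there is a shadow with $d_c>0$.
\end{cor}

We close the introduction with a plan of the paper. Section \ref{S2} collects preliminaries, and Section \ref{S6} proves Theorem \ref{sharp} and the applications. The proof of Theorem \ref{main} has three steps, carried out in Sections \ref{S3}, \ref{S4} and \ref{S5}.
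\begin{enumerate}
\item In a minimal diagram over $Y$, almost all of the boundary of each relator is glued to other boundary segments along thin bands. The cutting argument adapts ideas of Olshanskii \cite{Ols}.
\item Glued relators have short descriptions. A glued segment costs $\delta/2$ per unit of length in $X$, and a segment that is short in $Y$ or fixed by a nontrivial element costs $\delta_*$. Random relators need $(1-d)\delta$, and comparing these numbers gives $d_c$. Repeated relators are ordered by multiplicity, as in \cite{Oll1}.
\item The planar separator theorem \cite{LT} breaks an arbitrary diagram into pieces of bounded size. This takes the place of the Cartan--Hadamard theorem, and it also allows us to count the elements of $\bar G$.
\end{enumerate}

\section{Preliminaries}\label{S2}
\begin{no}
We fix a shadow, normalized by $\pi(o)=1$.
\begin{enumerate}
\item $\gamma_g:[0,\|g\|]\to Y$ is a chosen geodesic from $1$ to $g$. Geodesics of $Y$ are evaluated at integers, and we omit the rounding of lengths such as $\eta\ell$.
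\item $C$ is a constant depending only on the action and the shadow. It may change from line to line.
\item $\theta=\max\{\delta/2,\delta_*\}$. Thus $d<d_c$ means that $\mu:=(1-d)\delta-\theta$ is positive.
\end{enumerate}
\end{no}
By (S1), we have $\|g\|\le3D\ell$ for $g\in B(2\ell)$ and $\ell\ge2$.

\subsection{Hyperbolicity and acylindricity}
The first lemma is clear in a tree, and follows in general by tree approximation.

\begin{lemma}\label{fellow}
There is $K\ge1$ with the following property. Let $\gamma:[0,t]\to Y$ and $\gamma'$ be geodesics whose initial points, and whose terminal points, are at most $A$ apart. Then there is $\sigma$ with $|\sigma|\le A+K$ such that $d_Y(\gamma(\tau),\gamma'(\tau+\sigma))\le K$ for $A+K\le\tau\le t-A-K$.
\end{lemma}

\textit{Acylindricity} means that for every $A$ there are $R$ and $N_0$ such that, given two points at distance at least $R$, at most $N_0$ elements move both by at most $A$. We use the following facts from \cite{Osin}. Under such an action, a subgroup without loxodromic elements has bounded orbits, and the centralizer of a loxodromic element is virtually cyclic. An acylindrically hyperbolic group has finite centre.

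An element $t$ is \textit{WPD} if for every $A$ there is $n$ such that only finitely many elements move both a basepoint and its image under $t^n$ by at most $A$. A group that is not virtually cyclic and acts on a hyperbolic space with a loxodromic WPD element is acylindrically hyperbolic \cite{Osin}.

\begin{lemma}\label{centr}
If $u$ has infinite order, then $\delta_{C(u)}\le\delta_Y$.
\end{lemma}
\begin{proof}
If $C(u)$ has bounded orbits in $Y$, this is immediate. Otherwise $u$ commutes with a loxodromic element, and so it is loxodromic itself. Then $C(u)$ is virtually cyclic, and it grows linearly by (S1).
\end{proof}

\begin{lemma}\label{count}
For $0<\ve<1$ there are $C_\ve,L\ge1$ such that, for all $n,k\ge0$,
$$\sharp B(n)\le C_\ve e^{(\delta+\ve)n},\qquad\sharp\{g\in B(n):\|g\|\le k\}\le C_\ve e^{(\theta+\ve)n+Lk}.$$
\end{lemma}
\begin{proof}
By the definition of $\delta_Y$, there is $\eta>0$ such that the second bound holds with $L=0$ for $k\le\eta n$. For $k>\eta n$, use the first bound and take $L\ge(\delta+1)/\eta$.
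\end{proof}

\subsection{Planar separators}
\begin{thm}[{\cite[Theorem 2]{LT}}]\label{separator}
For every $\lambda>0$ there is $P$ such that, from any planar graph with $\nu$ vertices, one can delete at most $\lambda\nu$ vertices so that every remaining component has at most $P$ vertices.
\end{thm}

\section{Construct bands in polygons and diagrams}\label{S3}
\subsection{Bands}
The next lemma is a form of Olshanskii's polygon lemma \cite{Ols}. We prove it with a counting function in the style of Epstein and Fujiwara \cite{EF}. Let $K'$ bound the Hausdorff distance between a $(2,0)$-quasi-geodesic of $Y$ and a geodesic with the same endpoints.

\begin{lemma}\label{exposed}
Consider a geodesic $n$-gon in $Y$ in which some sides are declared \emph{long}, and the others have length at most $K'+2$. If any two edges on distinct long sides are more than $K'$ apart, then the perimeter is at most $Cn$.
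\end{lemma}
\begin{proof}
Orient the polygon. Give weight $1/2$ to each positively oriented edge of a long side, and weight $1$ to every other oriented edge of $Y$. Let $\rho(x,y)$ be the least weight of a path from $x$ to $y$, and put $\psi(x,y)=\rho(y,x)-\rho(x,y)$.

Paths of least weight are $(2,0)$-quasi-geodesics. So if $w$ is a centre of a geodesic triangle $xyz$, then $\rho(x,y)$ differs from $\rho(x,w)+\rho(w,y)$ by at most $C$, and likewise for the other ordered pairs. Hence $|\psi(x,y)+\psi(y,z)+\psi(z,x)|\le C$. Triangulating the polygon, we find that the sum of $\psi$ over its sides is at most $Cn$.

Let $[x,y]$ be a long side of length $a$. Then $\rho(x,y)\le a/2$. A path of least weight from $y$ to $x$ stays within $K'$ of this side, so it uses no edge of another long side. The discounted edges of $[x,y]$ decrease the distance to $y$, so the path has at least $a$ edges of weight $1$. Thus $\psi(x,y)\ge a/2$. On the remaining sides $\psi\ge-K'-2$, and the lemma follows.
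\end{proof}

A \textit{band} in a geodesic polygon is a pair of subsegments of distinct sides, of equal length, that stay $K$-close when one is run forwards and the other backwards. We regard the polygon as the boundary of a disc, and draw a band as a rectangle in the disc.

\begin{prop}\label{bands}
A geodesic $n$-gon in $Y$ has a family of at most $2n$ bands, with disjoint rectangles, that covers all but at most $Cn$ of its edges.
\end{prop}
\begin{proof}
A \textit{link} is a pair of edges on distinct sides at distance at most $K'$. Choose a maximal family of links that have no common edges and do not cross in the disc. The linked pairs of sides form an outerplanar graph, so there are at most $2n$ of them. For each such pair, take the rectangle spanned by its first and last links. Any link starting in this rectangle stays in it, so the rectangles do not overlap.

Replace the two ends of each rectangle by geodesics of length at most $K'+2$. The complementary regions become geodesic polygons with at most $9n$ sides in total. Declare long those sides that come from the original polygon. Two long sides of one region lie on distinct original sides, since a rectangle separates the two remaining parts of each side that it meets. By maximality, Lemma \ref{exposed} applies to every region. So at most $Cn$ edges are uncovered.

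Finally, Lemma \ref{fellow} turns each rectangle into a band, or discards it, at the cost of boundedly many edges.
\end{proof}

\subsection{Anchors}
A vertex of $\gamma_g$ may be far from $[o,go]$ in $X$. We now find enough points at which the two geodesics can be compared.

Choose $E\ge K$ so that two geodesics with $4D$-close endpoints lie within $E-K$ of each other. Then choose $R>3D$ and $N_0$ so that at most $N_0$ elements move two given points at distance at least $R-2E$ by at most $7E$.

\begin{lemma}\label{anchor}
For each $T\ge1$ there are a finite set $\Phi\subset G$ and a constant $M$ with the following property. To every $g\in G$ one can assign a set of \emph{marked times} $t\in[0,\|g\|-R]$, and \emph{anchors} $z_t\in G$, such that:
\begin{enumerate}
\item $\gamma_g(t)$ and $\gamma_g(t+R)$ lie within $E$ of $z_t\Phi$;
\item every subinterval of $[0,\|g\|]$ of length $C(|g|/T+T)$ contains a marked time;
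\item for marked times $t_1<\dots<t_q$,
$$|z_{t_1}|+|z_{t_1}^{-1}z_{t_2}|+\dots+|z_{t_q}^{-1}g|\le|g|+2qM.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Take $M$ from (S2). Choose a finite $1$-dense subset of the ball of radius $M+T$ about $o$. Join each pair of its images under $\pi$ by a geodesic, and let $\Phi$ be the set of vertices of these geodesics.

Divide $[o,go]$ at points $x_0,\dots,x_m$ into $m\le|g|/T+1$ segments of length at most $T$. Put $y_i=\pi(x_i)$ for $i<m$, and $y_m=g$. Apply Proposition \ref{bands} to the polygon formed by $\gamma_g$ and the geodesics $[y_i,y_{i+1}]$. Mark the initial time $t$ on $\gamma_g$ of every band of length at least $R$ that meets $\gamma_g$.

Suppose the other side of this band lies in $[y_i,y_{i+1}]$. By (S2), there is $z_t$ with $d_X(x_i,z_to)\le M$. By (S1), the endpoints of $z_t^{-1}[y_i,y_{i+1}]$ are $4D$-close to those of one of the geodesics defining $\Phi$. This gives (1).

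The uncovered edges and the bands shorter than $R$ have total length at most $C(m+1)$. Each band has length at most $CT$. This gives (2). Since bands do not cross, $i$ is a non-decreasing function of $t$, which gives (3).
\end{proof}

For $b\in G$, let $A(b)$ be the set of $z\in G$ such that, for some $t$, both $\gamma_b(t)$ and $\gamma_b(t+R)$ lie within $3E$ of $z\Phi$. Suppose that $z$ and $z'$ satisfy this with the same $t$ and the same two points of $\Phi$. Then $z'z^{-1}$ moves $\gamma_b(t)$ and $\gamma_b(t+R)$ by at most $6E$. Therefore
\begin{equation}\label{few}
\sharp A(b)\le N_0(\sharp\Phi)^2(\|b\|+1).
\end{equation}
Put $A^*(b)=A(b)^{-1}A(b)\cup\{b\}$.

Let $U$ be the set of nontrivial elements that move some two points of $\Phi$, at distance at least $R-2E$, by at most $7E$. This set is finite.

\subsection{Cutting diagrams}
A \textit{diagram} is a disc with $a\ge0$ holes, whose boundary is divided into edges, together with a labelling of the paths between vertices by elements of $G$. The labelling is multiplicative and homotopy invariant, and boundary edges have labels in $\Sigma^{\pm1}$. Each hole, read from a base vertex in one of the two directions, spells the word of $\gamma_{r_i}$ for some relator $r_i$.

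The fundamental group of a diagram is freely generated by loops around the holes. So a word is the outer boundary of a diagram with $a$ holes exactly when it represents a product of $a$ conjugates of the $r_i^{\pm1}$. Every closed curve has its label in $N$. A diagram is \textit{minimal} if $a$ is least possible for its outer word. In a minimal diagram, a simple closed curve with trivial label encloses no hole, since otherwise we could replace its interior by a disc.

\begin{lemma}\label{cuts}
Let $\Delta$ be a minimal diagram with $a$ holes whose outer boundary consists of $k$ geodesic words. Then $\Delta$ can be cut along $a$ arcs into a disc whose boundary reads a geodesic polygon in $Y$ with at most $k+5a$ sides, so that:
\begin{enumerate}
\item a band from a cut to a side that is not part of the same cut has length at most $K$;
\item if $N$ has no element $g\ne1$ with $\|g\|\le2K$, then a band from a cut to itself also has length at most $K$.
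\end{enumerate}
\end{lemma}
\begin{proof}
Call $\|g\|$ the \textit{size} of an arc with label $g$. Put $\Delta_0=\Delta$. Among the simple arcs of $\Delta_{j-1}$ from a vertex of the outer boundary to a vertex of a hole, choose one, $c_j$, of least size $s_j$. Subdivide it so that it spells a geodesic word, and cut along it to obtain $\Delta_j$. If $s_j=0$, the cut contributes no edges. Each step creates at most five new sides. Corresponding vertices of a band are joined in the disc $\Delta_a$ by a \textit{rung}, a simple arc of size at most $K$.

For (1), let $c_j$ be the cut in question, and the later one if there are two. Consider a rung starting at distance $s$ from the beginning of $c_j$. If it ends on the outer boundary of $\Delta_{j-1}$, then with the rest of $c_j$ it forms a competing arc of size at most $K+s_j-s$. Hence $s\le K$. If it ends on a hole of $\Delta_{j-1}$, then with the first part of $c_j$ it forms a competing arc of size at most $s+K$. Hence $s\ge s_j-K$. The same alternative holds along the whole band, which proves (1).

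For (2), a rung joining positions $s$ and $s'$ of $c_j$ gives a shortcut unless $|s-s'|\le K$. If both sides of the band lie on the same copy of $c_j$, then $s$ and $s'$ move in opposite directions, so the length is at most $K$. If they lie on opposite copies, an interior rung and the part of $c_j$ between its ends form a simple closed curve. This curve encloses the hole at the end of $c_j$. Its label lies in $N$ and has size at most $2K$, so it is trivial. This contradicts minimality.
\end{proof}

\section{Compression of glued relators}\label{S4}
In this section and the next we assume $0<d<d_c$. Fix $0<\ve<1$, put $\beta=\theta+\ve$, and take $L$ from Lemma \ref{count}.

The set of $a\in G$ with $a^{-1}Ua\cap U\ne\emptyset$ is a finite union of cosets of centralizers of nontrivial elements. So it has at most $C_Te^{\beta n}$ elements in $B(n)$, for some constant $C_T$. Let $T=T(\ell)$ tend to infinity so slowly that $T$, $M$, $C_T$, $\sharp\Phi$ and $\max_{y\in\Phi}\|y\|$ are at most $\log\ell$. Then there is $\xi=o(\ell)$, with $\xi\ge R+K$, such that for all $g\in B(\ell)$:
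\begin{itemize}
\item every subinterval of $[0,\|g\|]$ of length $\xi$ contains a marked time;
\item $d_Y(z_t,\gamma_g(t))\le\xi$ at every marked time $t$.
\end{itemize}

\subsection{Descriptions}
\begin{dfn}
Fix an integer $Q$ and a tuple $\mathbf b$ of elements of $B(\ell)$. A \textit{description} of $g$ relative to $\mathbf b$ is a factorization $g=a_1\cdots a_q$, with $q\le Q$ and $\sum|a_i|\le2\ell$, in which each factor $a=a_i$ is assigned one of four kinds.
\begin{enumerate}
\item \textit{Short}: $a$ is arbitrary. The cost is $\beta|a|+L\|a\|$.
\item \textit{Central}: $a^{-1}Ua\cap U\neq\emptyset$. The cost is $\beta|a|$.
\item \textit{New}: $a\in A^*(b)$ for some $b\in B(2\ell)$. The cost is $(\delta+\ve)|b|$.
\item \textit{Copy}: $a\in A^*(b)$, where $b$ is an entry of $\mathbf b$ or $b=a_1\cdots a_{i-1}$. The cost is $0$.
\end{enumerate}
The cost of the description is the sum of the costs of its factors.
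\end{dfn}

\begin{lemma}\label{code}
Fix $Q$ and $P$. If $\mathbf b$ has at most $P$ entries, then at most $e^{x+o(\ell)}$ elements have a description of cost at most $x$ relative to $\mathbf b$. The error is uniform in $\mathbf b$ and $x$.
\end{lemma}
\begin{proof}
There are polynomially many choices, in $\ell$, for the kinds of the factors and for the integer parts of the lengths that enter their costs. Fix these, and choose the factors from left to right. By Lemma \ref{count}, the bound on central elements and (\ref{few}), a factor of cost $y$ has at most $e^{y+o(\ell)}$ possible values.
\end{proof}

Let $W\subset B(\ell)$ be the set of elements with no description of cost at most $(\delta-\ve)\ell$ relative to the empty tuple. By Lemma \ref{code}, $\sharp W\ge\frac12\sharp B(\ell)$ for large $\ell$.

\subsection{Systems of gluings}
A \textit{system} consists of finitely many \textit{nodes} and \textit{gluings}. Each node $v$ has a \textit{type} and carries an element $g_v\in B(\ell)$. Nodes of the same type carry the same element. We write $\gamma_v$ for $\gamma_{g_v}$.

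A gluing between nodes $v$ and $v'$, possibly equal, is an isometry $\varphi:I\to I'$ between subintervals of $[0,\|g_v\|]$ and $[0,\|g_{v'}\|]$, together with $h\in G$ such that
$$d_Y\big(\gamma_v(\tau),h\gamma_{v'}(\varphi\tau)\big)\le K\qquad(\tau\in I).$$
The intervals on each node must have disjoint interiors. Let $f_v$ be the length of the part of $[0,\|g_v\|]$ that they do not cover. The \textit{free length} of the system is $f=\sum_vf_v$. The system is \textit{reduced} if $h\ne1$ whenever $v$ and $v'$ have the same type and $\varphi$ is increasing.

\begin{lemma}\label{compress}
There is $C_1\ge1$, depending only on $\delta$ and $\theta$, with the following property. For every $J$ there is $Q$ such that the following holds for large $\ell$.

Consider a reduced system with at most $J$ intervals on each node, and order its types linearly. Suppose it has $n+m$ nodes, $m$ of which are known to carry elements of $W$. Then each $g_v$ has a description, relative to the elements of the smaller types, of a cost $c_v$ such that
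$$\sum_vc_v\le\theta\ell n+\frac\delta2\ell m+C_1\big(\ve\ell(n+m)+Lf\big).$$
\end{lemma}
\begin{proof}
Let $\eta>0$ be small in terms of $\ve$, $L$ and $J$. On each node we select disjoint intervals with marked endpoints. The anchors at these endpoints cut $g_v$ into factors, and a selected interval $[t_1,t_2]$ gives the factor $z_{t_1}^{-1}z_{t_2}$. All the other factors will be declared short.

\textbf{Step 1.} Consider a gluing $\varphi:I\to I'$ of length at least $\eta\ell$. Say that $I$ is \textit{later} than $I'$ if $v'$ has smaller type than $v$, or if the types agree and $I'$ ends at least $\eta\ell$ before $I$ begins. Assume that this is the case.

Select $[t_1,t_2]\subset I$ with marked endpoints at distance between $3\xi$ and $4\xi$ from the ends of $I$. Select an interval of $v'$ inside $\varphi([t_1,t_2])$ in the same way. Let $a$ and $a'$ be the resulting factors of $g_v$ and $g_{v'}$. We claim that
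\begin{equation}\label{match}
a\text{ is a copy},\qquad a'\in A^*(a).
\end{equation}

The points $\gamma_{v'}(\varphi t_i)$ and $\gamma_{v'}(\varphi(t_i+R))$ lie within $E+K$ of $h^{-1}z_{t_i}\Phi$. If $v'$ has smaller type, this shows that $h^{-1}z_{t_i}\in A(g_{v'})$ for $i=1,2$. Hence $a\in A^*(g_{v'})$.

If the types agree, let $b=z_{t_1}$, which is the product of the factors preceding $a$. By Lemma \ref{fellow}, $\gamma_b$ stays $K$-close to $\gamma_v=\gamma_{v'}$ on $[2\xi,t_1-2\xi]$, up to a shift of the parameter. This interval contains $\varphi t_i$ and $\varphi(t_i+R)$. So $h^{-1}z_{t_i}\in A(b)$, and $a\in A^*(b)$.

Similarly, $z_{t_1}\gamma_a$ stays $K$-close to $\gamma_v$ on $[t_1+2\xi,t_2-2\xi]$. Therefore both anchors $z'$ that define $a'$ satisfy $z_{t_1}^{-1}hz'\in A(a)$. This proves (\ref{match}).

Since also $a'\in A^*(a')$, we can declare $a'$ new at cost $(\delta+\ve)\min\{|a|,|a'|\}$. The two factors together then cost at most $(\delta+\ve)(|a|+|a'|)/2$.

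\textbf{Step 2.} Ignore the gluings of length less than $100\eta\ell$. Apply Step 1 to every remaining gluing between different types. For a gluing between equal types, write $\gamma=\gamma_v=\gamma_{v'}$ and distinguish three cases.

(a) \emph{The map $\varphi$ is decreasing, or is a translation by at least $3\eta\ell$.} Cut $I$ into intervals of length $\eta\ell$, and discard the remainder. All but at most three of these are at distance at least $\eta\ell$ from their images. Apply Step 1 to each such pair.

(b) \emph{The map $\varphi$ is a translation by $s$, with $4K\le s<3\eta\ell$.} Exchanging $v$ and $v'$ if necessary, assume that $\varphi\tau=\tau-s$. Choose $k$ with $4\eta\ell\le ks\le7\eta\ell$. By iteration,
$$d_Y\big(\gamma(\tau),h^k\gamma(\tau-ks)\big)\le kK\le ks/4$$
whenever $\tau$ and $\tau-ks$ lie in $I$. Lemma \ref{fellow} gives $s'\ge2\eta\ell$ such that $d_Y(\gamma(\tau),h^k\gamma(\tau-s'))\le K$ on $I$, except within $O(\eta\ell)$ of its ends. This range also covers $I'$, except for a length $O(\eta\ell)$.

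On each of the two nodes, cut the common part into intervals of length $\eta\ell$. Each of these is later than its translate by $-s'$. The proof of the first half of (\ref{match}) shows that it gives a copy.

(c) \emph{The map $\varphi$ is a translation by less than $4K$.} Then $h$ moves each point of $\gamma(I\cup I')$ by at most $5K$, and $h\ne1$ because the system is reduced. So $z_t^{-1}hz_t\in U$ for every marked time $t$ with $[t,t+R]\subset I\cup I'$. In each of $I$ and $I'$, select one interval with endpoints between $3\xi$ and $4\xi$ from the ends. The corresponding factors are central.

\textbf{Step 3.} Each node has at most $4D/\eta$ selected intervals, which determines $Q$. By Lemma \ref{anchor}(3), the factors $a$ of $g_v$ satisfy $\sum|a|\le\ell+o(\ell)$. Its short factors satisfy
$$\sum\|a\|\le f_v+O(J\eta\ell)+o(\ell)\le f_v+\ve\ell/L,$$
if $\eta$ is small enough. Let $m_v$ be the sum of $|a|$ over the short and central factors of $g_v$. Sharing the cost of each pair from Step 1 between its two nodes, we get $\sum c_v\le\sum e_v$, where
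$$e_v=\frac{\delta+\ve}2(\ell-m_v)+\beta m_v+Lf_v+2\ve\ell.$$
Since $\beta\ge(\delta+\ve)/2$, we always have $e_v\le\theta\ell+Lf_v+4\ve\ell$.

Suppose that $g_v\in W$. Declare each factor $a$ that is neither short nor central to be new, with $b=a$. This is a description relative to the empty tuple, so
$$(\delta-\ve)\ell<(\delta+\ve)(\ell-m_v)+\beta m_v+Lf_v+2\ve\ell.$$
Thus $(\delta-\theta)m_v\le4\ve\ell+Lf_v$. It follows that $e_v\le\delta\ell/2+C_1(\ve\ell+Lf_v)$ for a suitable $C_1$. Summing over the nodes proves the lemma.
\end{proof}

\subsection{Bounded systems of random relators}
Draw one more independent uniform element $r_0\in B(\ell)$, which is \emph{not} used as a relator. We now consider systems with two kinds of nodes. An \textit{ordinary node} has an index $i\ge0$ as its type and carries $r_i$. A \textit{test node} carries an element of $W$, and no other node has its type. Put $C_2=C_1+3$, and assume from now on that $C_2\ve\le\mu/8$.

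\begin{prop}\label{local}
Fix $J$ and $P$. A.a.s., the following hold for reduced systems with at most $P$ nodes and at most $J$ intervals on each node.
\begin{enumerate}
\item A system with $n$ ordinary nodes, no test nodes and free length $f$ satisfies $\mu\ell n/2\le C_1Lf$.
\item For all $m\ge1$ and $f\ge0$, at most $\exp(\delta\ell m/2+C_2\ve\ell m+C_1Lf)$ tuples in $W^m$ occur as the test nodes of a system of free length at most $f$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $k\le P$, and let $x_1,\dots,x_k$ be integers in $[0,\ell^2]$. Let $\mathcal N(x_1,\dots,x_k)$ be the set of tuples $(i_1,\dots,i_k)$ of distinct indices such that each $r_{i_j}$ has a description of cost at most $x_j$ relative to $(r_{i_1},\dots,r_{i_{j-1}})$. Put
$$S_k=\ve\ell+\sum_{j\le k}\big(x_j-(1-d)\delta\ell\big).$$
By independence and Lemma \ref{code}, the expected size of this set is at most $e^{S_k-\ve\ell+o(\ell)}$. There are polynomially many vectors $(x_j)$. So Markov's inequality shows that a.a.s.
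\begin{equation}\label{good}
\sharp\mathcal N(x_1,\dots,x_k)\le e^{S_k}\quad\text{for all }k\text{ and }(x_j).
\end{equation}

Assume (\ref{good}), and take a system with $n$ ordinary nodes and $m$ test nodes. Order its $k$ ordinary types by decreasing multiplicity, $n_1\ge\dots\ge n_k\ge1$, and put the test nodes last. Apply Lemma \ref{compress}. Let $x_j$ be the least cost of a node of the $j$-th type, rounded up. Each set $\mathcal N(x_1,\dots,x_i)$ is nonempty, so $S_i\ge0$ for all $i\le k$. With $n_{k+1}=0$, summation by parts gives
$$\sum_jn_j\big(x_j-(1-d)\delta\ell\big)=\sum_i(n_i-n_{i+1})S_i-\ve\ell n_1\ge S_k-\ve\ell n.$$
Together with Lemma \ref{compress}, this yields
\begin{equation}\label{key}
S_k+\sum_{v\text{ test}}c_v\le-\frac\mu2\ell n+\Big(\frac\delta2+C_1\ve\Big)\ell m+C_1Lf.
\end{equation}
If $n=0$, this holds with $S_0=0$. Since $S_k\ge0$, statement (1) follows.

For (2), fix $k$, the $x_j$ and the integer parts of the costs of the test nodes. There are polynomially many choices. By (\ref{good}), there are then at most $e^{S_k}$ choices of the ordinary types. By Lemma \ref{code}, there are at most $e^{c_v+o(\ell)}$ choices for each test element in turn. Now apply (\ref{key}).
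\end{proof}

\section{Planar separators and large quotients}\label{S5}
\subsection{Breaking a diagram into bounded systems}
Put $C_3=29+3D$. Choose $0<\lambda\le\min\{\ve,1/2\}$ with $C_1LC_3\lambda\le\ve$. Take $P$ from Theorem \ref{separator}, and let $J=3D/\lambda$. These choices determine $Q$ and $W$. We assume that Proposition \ref{local} holds for the given sample.

Consider a minimal diagram $\Delta$ whose outer boundary is a concatenation of geodesic words. At most two of these are called \textit{free}, and their total length is $F$. Each of the others is a copy of $\gamma_g$ or its inverse, where either $g=r_0$ or $g\in W$. The holes and the copies of $\gamma_{r_0}$ are ordinary nodes, and the remaining non-free sides are test nodes. Let $\nu\ge1$ be the number of nodes.

We call $\Delta$ \textit{cancellable} if a path with trivial label joins the initial points of two oppositely oriented copies of $\gamma_{r_0}$.

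\begin{lemma}\label{break}
Suppose that $\Delta$ is not cancellable and that $\ell$ is large. After deleting at most $\lambda\nu$ nodes, the others can be divided into reduced systems, each with at most $P$ nodes and at most $J$ intervals on each node. The total free length of these systems is at most $F+C_3\lambda\ell\nu$. The induced partition of the nodes on the outer boundary is non-crossing.
\end{lemma}
\begin{proof}
Cut $\Delta$ by Lemma \ref{cuts}. The resulting polygon has at most $7\nu$ sides, so Proposition \ref{bands} gives at most $14\nu$ bands. Bands from nodes to cuts have length at most $K$. Bands from nodes to free sides have total length at most $F$. So the bands between nodes cover all but $F+C\nu$ of the length of the nodes.

Each band between nodes is a gluing. Its element $h$ is the label of the path that follows $\gamma_v$ from its initial point, crosses the band, and returns along $\gamma_{v'}$ to its initial point.

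Suppose that $v$ and $v'$ have the same type, that $\varphi$ is increasing, and that $h=1$. The two sides of a band run in opposite directions, so $v$ and $v'$ are distinct and oppositely oriented. They are not copies of $\gamma_{r_0}$, as $\Delta$ is not cancellable. Hence they are holes carrying a relator $r$. The path above can be pushed to a simple arc. The curve surrounding this arc and the two holes has label $r^{\pm1}hr^{\mp1}h^{-1}=1$, contrary to minimality. So the gluings are reduced.

Discard the bands shorter than $\lambda\ell$. This uncovers a length at most $28\lambda\ell\nu$, and leaves at most $J$ intervals on each node. The remaining bands are disjoint rectangles in $\Delta$, so they define a planar graph on the nodes. Delete at most $\lambda\nu$ nodes by Theorem \ref{separator}, which uncovers a further length at most $3D\lambda\ell\nu$. The components are the required systems. They are disjoint and connected in a disc, so the partition is non-crossing.
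\end{proof}

\begin{prop}\label{iso}
Put $c=\mu/(8C_1L)$. If $\Delta$ has no test nodes and is not cancellable, then $c\ell\nu\le F$.
\end{prop}
\begin{proof}
At least $\nu/2$ nodes survive in Lemma \ref{break}. Summing Proposition \ref{local}(1) over the systems gives $\mu\ell\nu/4\le C_1LF+\ve\ell\nu$. Since $\ve\le\mu/8$, the claim follows.
\end{proof}

\subsection{Hyperbolicity of the quotient}
\begin{proof}[Proof of Theorem \ref{main}(1)]
Fix one admissible value of $\ve$, and hence $c$. Given $1\ne g\in N$, apply Proposition \ref{iso} to a minimal diagram with the single free side $\gamma_g$. This gives the bound on the number of conjugates.

A subgroup with bounded orbits in $Y$ has an orbit of diameter at most $C$. So each of its elements is conjugate to an element with $\|\cdot\|\le C$. For large $\ell$, such a subgroup meets $N$ trivially.
\end{proof}

\begin{lemma}\label{wpd}
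A.a.s., $\bar Y=Y/N$ is hyperbolic, and the image $t$ of $r_0$ is a loxodromic WPD element for the action of $\bar G$ on $\bar Y$.
\end{lemma}
\begin{proof}
Since $Y$ is hyperbolic, $G$ has a presentation on $\Sigma$ with relations of bounded length and a linear isoperimetric inequality. Let $w$ be a word of length $k$ that represents an element of $N$. By Theorem \ref{main}(1), a minimal diagram for $w$ has $a\le k/(c\ell)$ holes. Regard each letter of $w$ as a side, and apply Lemma \ref{cuts} and Proposition \ref{bands}.

By Theorem \ref{main}(1), both parts of Lemma \ref{cuts} apply. So every band that meets a cut has length at most $K$, and the cuts have total length at most $C(k+a)$. The polygon therefore has perimeter at most $C(k+a\ell)$. Fill it over the presentation of $G$, reglue the cuts and fill the holes. We obtain a van Kampen diagram for $w$ over $\bar G$ whose area is linear in $k$. For fixed $\ell$ the relations have bounded length, so $\bar Y$ is hyperbolic \cite[III.H.2.9]{BH}.

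Take a geodesic word for $t^{-n}$ in $\bar Y$. With $n$ copies of $\gamma_{r_0}$ it bounds a minimal diagram. This diagram is not cancellable, since all the copies have the same orientation. Proposition \ref{iso} gives $d_{\bar Y}(1,t^n)\ge c\ell n$. So $t$ is loxodromic.

Now let $y\in\bar G$ move both $1$ and $t^n$ by at most $A$, and put $y'=t^{-n}yt^n$. The relation $y^{-1}t^ny't^{-n}=1$ bounds a minimal diagram with two free sides, of total length at most $2A$. If $n>A/(c\ell)$, then Proposition \ref{iso} shows that this diagram is cancellable. Modulo $N$, the label of a path depends only on its endpoints. So $t^iy't^{-j}=1$ for some $i,j$, and $y\in\langle t\rangle$. Only finitely many powers of $t$ move $1$ by at most $A$. Hence $t$ is WPD.
\end{proof}

\subsection{Counting collisions: end of the proof of Theorem \ref{main}}
Keep the constant $c$ of Theorem \ref{main}(1). Now take $\ve$ arbitrarily small, with its own $L,\lambda,P$ and $W$. For $m\ge1$, let $Z_m$ be the number of tuples $(w_1,\dots,w_{2m})\in W^{2m}$ such that
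$$w_1\cdots w_m=w_{m+1}\cdots w_{2m}\quad\text{in }\bar G.$$

Such a tuple gives a minimal diagram with $2m$ test nodes and no free side. By Theorem \ref{main}(1), it has at most $6Dm/c$ holes. So $\nu\le C_4m$, where $C_4=2+6D/c$ does not depend on $\ve$. Apply Lemma \ref{break}, and record the following data:
\begin{itemize}
\item which test nodes are deleted;
\item the non-crossing partition of the other test nodes;
\item the free length of each system that contains a test node.
\end{itemize}
There are at most $\big(8(3DP\ell+1)\big)^{2m}$ possible records.

Fix a record. There are at most $\ve C_4m$ deleted nodes, each with at most $\sharp B(\ell)$ possible values. The free lengths $f$ satisfy $C_1L\sum f\le\ve C_4\ell m$. Multiplying the bounds of Proposition \ref{local}(2) over the systems, we find
$$Z_m\le\exp\big((\delta+C_5\ve)\ell m\big)\qquad\text{for all }m\ge1.$$
Here $C_5$ does not depend on $\ve$, and $\ell$ is large in terms of $\ve$ but independently of $m$.

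For large $\ell$ we have $\sharp W\ge e^{(\delta-\ve)\ell}$. By the Cauchy--Schwarz inequality, the products $w_1\cdots w_m$ take at least
$$(\sharp W)^{2m}/Z_m\ge\exp\big((\delta-(C_5+2)\ve)\ell m\big)$$
values in $\bar G$. All of them lie in the image of $B(m\ell)$. Letting $m\to\infty$ gives $\delta_{\bar G}\ge\delta-(C_5+2)\ve$. Also $r_1\ne1$ a.a.s., so $N$ is nontrivial and hence infinite. This proves (3).

The group $G$ contains a non-abelian free subgroup, so $\delta>0$, and a.a.s.\ $\delta_{\bar G}>0$. If $\bar G$ were virtually cyclic, it would grow linearly, by (S1) and because $t$ is loxodromic. So Lemma \ref{wpd} shows that $\bar G$ is acylindrically hyperbolic. This proves (2) and completes the proof of Theorem \ref{main}. \qed

\section{Computing the critical density}\label{S6}
We shall repeatedly use the following consequence of independence.
\begin{equation}\label{hit}
\parbox{0.84\textwidth}{If $\alpha>(1-d)\delta$, then any given subset of $B(\ell)$ with at least $e^{\alpha\ell}$ elements a.a.s.\ contains a relator.}
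\end{equation}

\subsection{Proof of Theorem \ref{sharp}}
Suppose that $d>1/2$, and fix $s\in G$. As long as fewer than $e^{\delta\ell/2}$ distinct elements of $B(\ell-|s|)$ have been drawn, the next draw gives a new one with probability at least $e^{-o(\ell)}$. So the first half of the sample a.a.s.\ contains $e^{\delta\ell/2}$ distinct such elements. By (\ref{hit}), the second half a.a.s.\ contains one of their right translates by $s$. Thus $s\in N$ a.a.s., which proves both assertions when $d>1/2$.

If $\delta_Y>(1-d)\delta$, apply (\ref{hit}) to the set $\{g\in B(\ell)\setminus\{1\}:\|g\|\le\eta\ell\}$, along a sequence of radii realizing its growth rate.

In the remaining case there is $u\ne1$ with $\delta_{C(u)}>(1-d)\delta$. The centre of $G$ is trivial, so some $s$ does not commute with $u$. Along a sequence of radii, (\ref{hit}) a.a.s.\ gives a relator in $C(u)s$. Then $N$ contains the fixed nontrivial element $[s,u]$. \qed

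\subsection{Applications to mapping class groups: proof of Theorem \ref{mcg}}
Put $h=6g-6$. For $g\ge3$, the group $G$ is perfect, has no nontrivial finite normal subgroup, and is normally generated by the Dehn twist $T_\alpha$ about a nonseparating curve $\alpha$ \cite{FM}.

Let $Y$ be the curve graph, and let $\pi$ assign to each hyperbolic surface a shortest curve. The graph $Y$ is hyperbolic and (S1) holds \cite{MM}, and the action is acylindrical \cite{Bow}. By Wolpert's inequality, lengths change by a factor at most $e^{2T}$ over Teichm\"uller distance $T$. So if $x$ is sufficiently thin and $d_X(x,x')\le T$, then $\pi x$ and $\pi x'$ are equal or disjoint. Mumford's compactness theorem now gives (S2).

We use three results on Teichm\"uller space.
\begin{enumerate}
\item[(T1)] For a surface of finite type, the number of mapping classes moving a given point by at most $n$ is $e^{(h'+o(1))n}$, where $h'$ is the real dimension of the Teichm\"uller space. See \cite{ABEM}, and \cite{DM} for the statement with punctures.
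\item[(T2)] For every $\ve>0$ there is $\ve_0>0$ with the following property. For $0\le\kappa\le1$, the number of $\phi\in B(n)$ such that $[o,\phi o]$ spends a fraction at least $\kappa$ of its time in the $\ve_0$-thin part is $O(e^{(h-\kappa+\ve)n})$. This is \cite[Theorem 1.7]{EMR} with $j=1$, summed over the finitely many strata.
\item[(T3)] For $\ve_0,\ve>0$ there is $p>0$ with the following property. If a sufficiently long geodesic $[x,x']$ spends a fraction at least $\ve$ of its time in the $\ve_0$-thick part, then $d_Y(\pi x,\pi x')\ge p\,d_X(x,x')$ \cite[Theorem 3.10]{DDM}.
\end{enumerate}

\textbf{Step 1: $\delta_*\le h-1$.} Fix $\ve>0$, and take $\ve_0$ from (T2). Let $\phi\in B(n)$ satisfy $\|\phi\|\le\eta n$, with $\eta$ small and $n$ large. Either $|\phi|\le n/2$, or (T3) shows that $[o,\phi o]$ spends a fraction at least $1-\ve$ of its time in the thin part. By (T1) and (T2), we get $\delta_Y\le\max\{h/2,\,h-1+2\ve\}$. Hence $\delta_Y\le h-1$.

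By Lemma \ref{centr}, it remains to consider elements $u\ne1$ of finite order. The fixed set of $u$ is isometric to the Teichm\"uller space of the quotient orbifold. Since $g\ge3$, it is a proper complex submanifold, so its real dimension is at most $h-2$. The group $C(u)$ acts on it by mapping classes, with finite kernel. By (T1), $\delta_{C(u)}\le h-2$.

Thus $d_c\ge1/h$. Curve stabilizers have bounded orbits in $Y$, so Theorem \ref{main} gives assertion (1).

\textbf{Step 2: collapse.} Let $H$ be the subgroup that preserves $\alpha$ and each of its sides. It centralizes $T_\alpha$, and $H/\langle T_\alpha\rangle$ is the pure mapping class group of $S_{g-1,2}$.

By Minsky's theorem \cite{Min}, the region where $\alpha$ is short is, up to an additive error, the product of the Teichm\"uller space of $S_{g-1,2}$ and a horoball of curvature $-4$, with the supremum metric. By (T1), there are $e^{(h-2+o(1))n}$ elements of $H/\langle T_\alpha\rangle$ that move a basepoint of the first factor by at most $n$. A twist of order $k$ moves a point of the horoball by $\log|k|+O(1)$. So each of these elements has at least $C^{-1}e^n$ lifts that move the second coordinate by at most $n$. Therefore
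$$\sharp(H\cap B(n))\ge e^{(h-1-o(1))n};$$
compare the count of reducible classes in \cite{DM}.

Let $d>1/h$. By (\ref{hit}), a.a.s.\ there is a relator in $Hs$ for each $s$ in a fixed finite generating set. So $H$ maps onto $\bar G$, and the image of $T_\alpha$ is central. Since $T_\alpha$ normally generates $G$, the group $\bar G$ is cyclic. Since $G$ is perfect, $\bar G$ is trivial. \qed

\subsection{Applications to relatively hyperbolic groups: proof of Corollaries \ref{klein} and \ref{relhyp}}
\begin{lemma}\label{factor}
Let $V\subset G$ and $A>0$. Suppose that each $g\in G$ is a product of at most $A(\|g\|+1)$ elements $v_i\in V$ with $\sum|v_i|\le|g|+A(\|g\|+1)$. Then $\delta_Y\le\delta_V$.
\end{lemma}
\begin{proof}
For $s>\delta_V$, the sum $p=1+\sum_{v\in V}e^{-s|v|}$ is finite. With $k=A(\eta n+1)$, there are at most $e^{s(n+k)}p^k$ elements $g\in B(n)$ with $\|g\|\le\eta n$. Let $n\to\infty$ and then $\eta\to0$.
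\end{proof}

In both corollaries, $\Sigma$ is the union of a finite generating set and the peripheral subgroups $P_i$. The action on $Y$ is acylindrical \cite{Osin}. For a word metric, (S1) and (S2) are immediate.

In the Kleinian case, let $X$ be the convex hull of the limit set. Choose an invariant family of disjoint horoballs with cocompact complement in $X$. Let $\pi$ send each horoball into the corresponding peripheral coset, and any other point to a nearest orbit point. Then (S1) and (S2) hold.

In both cases there is $A$ such that each vertex $v$ of a geodesic $[1,g]$ in $Y$ has $vo$ within $A$ of $[o,go]$; see \cite[Lemma 8.8]{Hru} and \cite[Section 4]{Farb}. Let $v_0,\dots,v_k$ be the vertices of $\gamma_g$. Applying this to the initial segments gives
$$|v_{i+1}|\ge|v_i|+|v_i^{-1}v_{i+1}|-2A.$$
So Lemma \ref{factor} applies with $V=\Sigma$. Since $P_i\subset\Sigma$, we obtain $\delta_Y=\max_i\delta_{P_i}$, and $\delta_Y=0$ if there are no peripheral subgroups.

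Below $d_c$, the $P_i$ embed in $\bar G$. In the first part of the proof of Lemma \ref{wpd}, fill the polygon over a finite relative presentation of $G$. This gives a finite relative presentation of $\bar G$ with linear relative Dehn function. That is relative hyperbolicity in the sense of \cite{OsinRel}, and Corollary \ref{relhyp} follows.

A cusp of rank $k$ contains a subgroup $H\cong\mathbb Z^k$ with $\sharp(H\cap B(n))\asymp e^{kn/2}$. So $\delta_*=k/2$ in Corollary \ref{klein}, by Lemma \ref{centr}. If $d>1-k/(2\delta)$, then (\ref{hit}) shows as before that $H$ a.a.s.\ maps onto $\bar G$. If $d>1/2$, then $\bar G$ is a.a.s.\ trivial by Theorem \ref{sharp}. \qed

\subsection{Actions with a contracting element: proof of Corollary \ref{positive}}
\begin{lemma}\label{exist}
A proper action of a non-elementary group with a contracting element has a shadow. If the action is statistically convex-cocompact, the shadow can be chosen with $\delta_Y<\delta$.
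\end{lemma}
\begin{proof}
Let $f$ be a contracting element and $E(f)$ its maximal elementary subgroup. Put $\ax=E(f)o$ and $\mathbb S=\{g\ax:g\in G\}$. For a large threshold, the projection complex $Y$ of $\mathbb S$ is a hyperbolic graph on which $G$ acts coboundedly, acylindrically and non-elementarily \cite{BBF,BBFS}. Two axes are adjacent in $Y$ when the distance between their projections to every other axis is below the threshold.

Put $\pi(x)=g\ax$, where $go$ is a nearest orbit point to $x$. Let $C_0$ be the contracting constant. The geodesic $[x,go]$ meets the $C_0$-neighbourhood of $Go$ only in a final segment of length $C_0$. So its projection to every axis is uniformly bounded. Suppose that $[x,x']$ has length at most $1$ or avoids this neighbourhood. Then its projections are uniformly bounded too. So $\pi x$ and $\pi x'$ are equal or adjacent if the threshold is large. This gives (S1) and (S2).

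For $g\in G$, the axes on which $\ax$ and $g\ax$ have projection distance above the threshold form, in their natural order, a quasi-geodesic in $Y$ \cite{BBFS}. So there are at most $C(\|g\|+1)$ of them. Joining the projections of consecutive axes to each other gives an admissible path from $o$ to $go$, as in \cite[Section 4]{HLY}. The geodesic $[o,go]$ passes, in order, within bounded distance of the corners of this path \cite[Proposition 2.7]{Yang}.

Hence Lemma \ref{factor} applies with $V=E(f)\cup V_0$. Here $V_0$ consists of the $v$ such that $[o,vo]$ has projection at most a fixed constant to every axis. The elements of $V_0$ are barrier-free for a high power of $f$. For a statistically convex-cocompact action, this implies $\delta_{V_0}<\delta$ \cite[Theorem C]{Yang}. Since $\delta_{E(f)}=0$, the lemma follows.
\end{proof}

For a word metric on an acylindrically hyperbolic group, take any shadow. Ding and Yang \cite{DY2} proved that $\{g:\|g\|\le\eta|g|\}$ has growth rate less than $\delta$ for some $\eta>0$. An element of $B(n)$ with $\|g\|\le\eta n/2$ lies in this set or in $B(n/2)$. So $\delta_Y<\delta$ in this case as well. For torsion-free $G$, Lemma \ref{centr} gives $\delta_*=\delta_Y$, and Corollary \ref{positive} follows. \qed

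\begin{thebibliography}{99}
\bibitem{ABMNR} C. Abbott, D. Berlyne, G. Mangioni, T. Ng and A. Rasmussen, \emph{Random quotients preserve acylindrical and hierarchical hyperbolicity}, preprint, 2025.
\bibitem{Ash} C. Ashcroft, \emph{Property (T) in random quotients of hyperbolic groups at densities above $1/3$}, arXiv:2202.12318.
\bibitem{ABEM} J. Athreya, A. Bufetov, A. Eskin and M. Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. 161 (2012).
\bibitem{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).
\bibitem{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. 65 (2019).
\bibitem{Bow} B. Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. 171 (2008).
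\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{CT} I. Choi and H. Talbott, \emph{Random quotients of hyperbolic spaces with respect to WPD actions and linear connectivity of the boundary}, arXiv:2610.21141.
\bibitem{DY1} L. Ding and W. Yang, \emph{Sublinear projection tracking in acylindrically hyperbolic groups}, arXiv:2607.25555.
\bibitem{DY2} L. Ding and W. Yang, \emph{Growth gaps and exponential genericity in acylindrically hyperbolic groups}, arXiv:2607.25578.
\bibitem{DDM} S. Dowdall, M. Duchin and H. Masur, \emph{Statistical hyperbolicity in Teichm\"uller space}, Geom. Funct. Anal. 24 (2014).
\bibitem{DM} S. Dowdall and H. Masur, \emph{Counting mapping classes by Nielsen--Thurston type}, arXiv:2305.03721.
\bibitem{EKMNS} E. Einstein, S. Krishna M S, M. Montee, T. Ng and M. Steenbock, \emph{Random quotients of free products}, arXiv:2502.08630.
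\bibitem{EF} D. Epstein and K. Fujiwara, \emph{The second bounded cohomology of word-hyperbolic groups}, Topology 36 (1997).
\bibitem{EMR} A. Eskin, M. Mirzakhani and K. Rafi, \emph{Counting closed geodesics in strata}, Invent. Math. 215 (2019).
\bibitem{Farb} B. Farb, \emph{Relatively hyperbolic groups}, Geom. Funct. Anal. 8 (1998).
\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.
\bibitem{Gro} M. Gromov, \emph{Asymptotic invariants of infinite groups}, LMS Lecture Note Ser. 182, 1993.
\bibitem{HLY} Z. He, J. Liu and W. Yang, \emph{Large quotients of group actions with a contracting element}, arXiv preprint, 2020.
\bibitem{Hru} G. C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).
\bibitem{LT} R. Lipton and R. Tarjan, \emph{Applications of a planar separator theorem}, SIAM J. Comput. 9 (1980).
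\bibitem{MT} J. Maher and G. Tiozzo, \emph{Random walks, WPD actions, and the Cremona group}, Proc. Lond. Math. Soc. 123 (2021).
\bibitem{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999).
\bibitem{Min} Y. Minsky, \emph{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. 83 (1996).
\bibitem{Oll1} Y. Ollivier, \emph{Sharp phase transition theorems for hyperbolicity of random groups}, Geom. Funct. Anal. 14 (2004).
\bibitem{Oll2} Y. Ollivier, \emph{Growth exponent of generic groups}, Comment. Math. Helv. 81 (2006).
\bibitem{Ols} A. Yu. Olshanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. 3 (1993).
\bibitem{OsinRel} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).
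\bibitem{Osin} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{Tsai} T.-H. Tsai, \emph{Freiheitssatz and phase transition for the density model of random groups}, arXiv:2111.08958.
\bibitem{Yang} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019).
\end{thebibliography}
\end{document}
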